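# Positive solutions of minimal growth for the $p$-Laplacian with a potential: variational characterization and uniqueness for measure data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pinchover and Tintarev gave a variational condition that characterizes positive solutions of minimal growth of $-\Delta_pu+V|u|^{p-2}u=0$ when $p=2$. For $p\ne2$ they proved only that it is sufficient, and only when $\nabla u$ does not vanish. We prove that it is necessary and sufficient for every $p\in(1,\infty)$, with no gradient hypothesis and with measurable coefficients. This also proves their conjecture that minimal growth is a property of the germ at infinity. We then extend their comparison principle across arbitrary singularities. In the subcritical case, solutions of minimal growth correspond bijectively to nonzero compactly supported nonnegative measures. The main tool is a Kato inequality for $\mathcal A$-superharmonic functions that remains valid on sets of capacity zero. It also gives uniqueness of renormalized solutions of the Dirichlet problem $-\Delta_pu=\mu$ for every finite measure $\mu\ge0$.

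## 1. Introduction

### 1.1. Setting

Let $\Omega\subset\mathbb R^n$ be a domain, $n\ge2$, $1<p<\infty$ and $V\in L^\infty_{\rm loc}(\Omega)$. Put
$$Q'u=-\operatorname{div}\mathcal A(x,\nabla u)+V|u|^{p-2}u .$$
The field $\mathcal A(x,\xi)$ is measurable in $x$ and continuous in $\xi$. We suppress $x$ and write
$$F(\xi)=\mathcal A(\xi)\cdot\xi,\qquad D(\xi,\zeta)=(\mathcal A(\xi)-\mathcal A(\zeta))\cdot(\xi-\zeta).$$
We assume the following, with constants locally uniform in $x$.

* **(A1)** $\mathcal A(t\xi)=|t|^{p-2}t\,\mathcal A(\xi)$ for $t\neq0$, and $|\mathcal A(\xi)|\le C|\xi|^{p-1}$.
* **(A2)** For each $\varepsilon>0$ there is $C_\varepsilon>0$ with $|\xi-\zeta|^p\le C_\varepsilon D(\xi,\zeta)+\varepsilon(|\xi|^p+|\zeta|^p)$.
* **(A3)** $F$ is $C^1$ in $\xi$, and $\nabla_\xi F=p\mathcal A$.

Condition (A2) is uniform monotonicity. It implies $F(\xi)\ge c|\xi|^p$, and $D(\xi,\zeta)>0$ for $\xi\ne\zeta$. The conditions hold for the $p$-Laplacian, and for $F=(A(x)\xi\cdot\xi)^{p/2}$ with $A$ measurable, symmetric, locally bounded and locally uniformly elliptic.

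Solutions, subsolutions and supersolutions of $Q'u=0$ are weak ones, in $W^{1,p}_{\rm loc}$. We assume that there is a positive solution $h$ in $\Omega$, and we fix one. By [PT1, HPR], this is equivalent to
$$Q(\varphi):=\int_\Omega F(\nabla\varphi)+V|\varphi|^p\ge0\qquad(\varphi\in C_c^\infty(\Omega)).$$
The functional $Q$ is *critical* if there are a ball $B\Subset\Omega$ and $0\le\varphi_j\in C_c^\infty(\Omega)$ with $\int_B\varphi_j^p=1$ and $Q(\varphi_j)\to0$. Otherwise it is *subcritical*.

Let $K_0\subset\Omega$ be compact. A positive solution $u$ in $\Omega\setminus K_0$ has *minimal growth*, written $u\in\mathcal M_{\Omega,K_0}$, if the following holds. Let $K\subset\Omega$ be any nonempty smooth compact set with $K_0\subset\operatorname{int}K$, and let $v\in C(\Omega\setminus\operatorname{int}K)$ be positive and a supersolution in $\Omega\setminus K$. Then $u\le v$ on $\partial K$ implies $u\le v$ in $\Omega\setminus K$.

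For $\varphi\ge0$ and $u>0$, the Picone Lagrangian is
$$L(\varphi,u)=F(\nabla\varphi)-\mathcal A(\nabla u)\cdot\nabla(\varphi^pu^{1-p})\ge0 .$$
For the $p$-Laplacian this is $p$ times the Lagrangian of [PT2].

A function $u:\Omega\to(0,\infty]$ is *$Q$-superharmonic* if it is finite a.e., it equals its essential lower limit at each point, and $\min(u,kh)$ is a supersolution for every $k>0$. In Section 5 we show that this does not depend on $h$ and that $Q'u$ is then a Radon measure. All measures in this paper are nonnegative.

### 1.2. The best previous results

**Variational characterization.** Pinchover and Tintarev proved that condition (c) of Theorem A below characterizes minimal growth for $p=2$ [PT2, Theorem 6.1]. For $p\neq2$ they proved sufficiency, and a comparison principle outside a compact set, assuming that $\nabla u$ never vanishes [PT2, Theorems 7.1 and 7.3]. They proved (b)$\Rightarrow$(a) assuming the strong comparison principle [PT2, Proposition 5.2]. The case $K_0=\emptyset$ of that implication is Conjecture 6.2 of [PT3].

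Liskevich, Lyakhova and Moroz [LLM, Theorem 2.7] proved a comparison principle under a closely related null-sequence condition. The existence and criticality theory was extended to measurable coefficients and Morrey potentials in [PP, HPR].

**One pole.** For the $p$-Laplacian with a potential, $\mathcal M_{\Omega,\{x_0\}}$ is nonempty, and its singularity is removable exactly in the critical case [PT2, Theorems 5.7, 5.8 and 5.10]. It is a single ray, by [PT1] for $p\le n$ and [FP] for $p>n$; see [KV] for $V=0$. Garofalo [G] recently proved uniqueness of the fundamental solution for $V=0$ and measurable, homogeneous, uniformly monotone fields on Carnot groups.

**Measure data.** Let $V=0$ and let $\Omega$ be bounded. Renormalized solutions of the Dirichlet problem exist for all finite measures [DMOP]. Uniqueness is known for measures that do not charge sets of zero $p$-capacity [BGO, KX], which covers $p>n$. For the $p$-Laplacian it is also known when $p=2$ and when $p=n$ [GIS]. There are further results under a priori assumptions on the difference of two solutions [DMOP].

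To my knowledge, uniqueness for general $\mu\ge0$ has remained open, even for the $p$-Laplacian; see the account in [PV, Section 3]. That paper also asks whether a minimal solution in $\mathbb R^n$ exists when the measure may charge sets of zero capacity.

### 1.3. New results

Let $u$ be positive, continuous and in $W^{1,p}_{\rm loc}$ on $\Omega\setminus K_0$. We consider the following condition on its germ at infinity.

> **(N)** There are a compact set $K$ with $K_0\subset K\subset\Omega$ and functions $0\le\varphi_j\in (W^{1,p}_{\rm loc}\cap L^\infty_{\rm loc})(\Omega\setminus K)$, each vanishing outside a compact subset of $\Omega$, such that $\varphi_j\to u$ a.e. and $\int_{\Omega\setminus K}L(\varphi_j,u)\to0$.

**Theorem A.** *Let $K_0\subset\Omega$ be compact, possibly empty, and let $u$ be a positive solution in $\Omega\setminus K_0$. The following are equivalent.*

* (a) *$u\in\mathcal M_{\Omega,K_0}$.*
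* (b) *$u\in\mathcal M_{\Omega,K_1}$ for some compact $K_1\supset K_0$.*
* (c) *For every smooth open set $U$ with $K_0\subset U\Subset\Omega$ and every nonempty open $B\Subset\Omega\setminus\overline U$, there are $0\le\varphi_j\in C_c^\infty(\Omega)$ with*
$$\int_B\varphi_j^p=1,\qquad \int_{\Omega\setminus\overline U}L(\varphi_j,u)\to0 .$$
* (d) *$u$ satisfies* (N).

We say that a $Q$-superharmonic function has *minimal growth* if it belongs to $\mathcal M_{\Omega,K}$ for some compact $K$.

**Theorem B.**

1. *Let $u,v$ be $Q$-superharmonic, with $u$ of minimal growth. If $0\ne Q'u\le Q'v$, then $u\le v$.*
2. *If $Q$ is subcritical, then $u\mapsto Q'u$ is a bijection from the $Q$-superharmonic functions of minimal growth onto the nonzero compactly supported Radon measures in $\Omega$. We denote its inverse by $\mu\mapsto\mathcal G\mu$.*
3. *Let $K\subset\Omega$ be a nonempty compact set of zero $p$-capacity, or a single point. If $Q$ is subcritical, then $\mathcal M_{\Omega,K}=\{\mathcal G\mu:\mu\ne0,\ \operatorname{supp}\mu\subset K\}$. If $Q$ is critical, then $\mathcal M_{\Omega,K}=\{ch:c>0\}$.*
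4. *Let $\sigma\neq0$ be any Radon measure in $\Omega$. If some $Q$-superharmonic $v$ satisfies $Q'v\ge\sigma$, then there is a least such $v$, and it satisfies $Q'v=\sigma$.*

With $\Omega=\mathbb R^n$ and $V=0$, part 4 answers the question of [PV] for fields satisfying (A1)–(A3).

The next two theorems concern $V=0$ and use only (A1) and (A2). We write $\mu[u]=-\operatorname{div}\mathcal A(\nabla u)$ for the Riesz measure of an $\mathcal A$-superharmonic function.

**Theorem C.** *Let $\Omega$ be bounded, and let the constants in* (A1), (A2) *be uniform in $\Omega$. Let $\mu\le\nu$ be finite measures. Let $u,v$ be renormalized solutions of*
$$-\operatorname{div}\mathcal A(\nabla u)=\mu,\qquad -\operatorname{div}\mathcal A(\nabla v)=\nu$$
*with zero boundary values. Then $u\le v$ a.e. In particular, the renormalized solution is unique for every finite measure $\mu\ge0$.*

**Theorem D.** *Let $u,v$ be positive $\mathcal A$-superharmonic functions in an open set $G\subset\mathbb R^N$. Let $\omega$ be a Radon measure with $\omega\le\mu[u]$ and $\omega\le\mu[v]$. Then $\mu[\min(u,v)]\ge\omega$.*

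*More precisely, let $\theta(s)=\int_0^s\theta'$, where $0\le\theta'\in C_c(0,\infty)$ and $\int\theta'=1$. Put*
$$\Lambda_\theta=-\operatorname{div}\big[(1-\theta(u-v))\mathcal A(\nabla u)+\theta(u-v)\mathcal A(\nabla v)\big].$$
*Then*
$$\Lambda_\theta\ \ge\ \omega+\theta'(u-v)D(\nabla u,\nabla v)\,dx. \tag{1.1}$$

To my knowledge, all four theorems are new already for the $p$-Laplacian. Signed measures, non-homogeneous fields and locally unbounded potentials are not treated here.

**Sources of the ideas.** The linear case of the inequality for $\min(u,v)$ is contained in [BP]. Step 1 of its proof below is a truncated form of the quotient estimate that Garofalo [G] uses at a single pole. The test functions in Proposition 6.3 are those of [LLM]. Absorbing a potential by adding a variable is a classical device for linear equations. The main new step is the analysis at generic points of an arbitrary singular measure, in Steps 2–5 of Section 3.

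## 2. Quoted facts

For $Q'u=0$ we use the Harnack inequality, interior Hölder estimates, and continuity up to a smooth boundary for continuous Sobolev boundary data. The continuity statements also hold with a bounded right-hand side. See [MZ, Chapters 3 and 4].

In the rest of this section $V=0$, the field $\mathcal A$ satisfies (A1) and (A2) uniformly in $G\subset\mathbb R^N$, and $u\ge0$ is $\mathcal A$-superharmonic in $G$. In Sections 2–5 we write $u_k=\min(u,k)$ and $\nabla u=\lim_k\nabla u_k$.

**(F1) Basic properties** [HKM, Chapters 3, 7, 10 and 21].

The function $u$ is quasicontinuous and equals its essential lower limit. The set $\{u=\infty\}$ has zero $p$-capacity. Minima of $\mathcal A$-superharmonic functions, and their a.e. finite increasing limits, are $\mathcal A$-superharmonic. The locally bounded $\mathcal A$-superharmonic functions are exactly the lower semicontinuous regularizations of locally bounded supersolutions. Relatively closed sets of zero capacity are removable for nonnegative $\mathcal A$-superharmonic functions.

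By the weak Harnack and Caccioppoli inequalities, there is $q\in(p-1,p)$ such that
$$\Big(r^{-N}\int_{B_r}\big(u^q+r^q|\nabla u|^q\big)\Big)^{1/q}\le C\inf_{B_r}u\qquad\text{if }B_{4r}\subset G. \tag{2.1}$$
If $u>0$, then $\log u\in W^{1,p}_{\rm loc}$, and for $B_{8r}\subset G$,
$$\int_{B_r}|\nabla\log u|^p\le Cr^{N-p},\qquad \mu[u](B_r)\le Cr^{N-p}\big(\inf_{B_r}u\big)^{p-1}. \tag{2.2}$$
The second inequality follows from (2.1) and a cutoff.

The measure $\mu[u_k]$ does not charge sets of zero capacity. For bounded, compactly supported, quasicontinuous $\psi\in W^{1,p}$ we have $\int\mathcal A(\nabla u_k)\cdot\nabla\psi=\int\psi\,d\mu[u_k]$.

**(F2) Wolff estimate** [KM2, Theorem 1.6]. Let $p\le N$, $B_s=B(x,s)$ and $B_{3R}\subset G$. Then
$$u(x)\le C\inf_{B_R}u+C\int_0^{2R}\Big(\frac{\mu[u](B_s)}{s^{N-p}}\Big)^{\frac1{p-1}}\frac{ds}s .$$

We need a truncated form. For $r<R$, let $P$ be the Poisson modification of $u$ in $B_{r/2}$. Then $P\le u$ and $P(x)\ge\inf_{B_r}u$. We have $\mu[P](B_s)=0$ for $s\le r/2$. For $s>r/2$ we have $\mu[P](B_s)=\mu[u](B_s)$, because $P=u$ outside $\overline B_{r/2}$. Applying (F2) to $P$ gives
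$$\inf_{B_r}u\le C\inf_{B_R}u+C\int_{r/2}^{2R}\Big(\frac{\mu[u](B_s)}{s^{N-p}}\Big)^{\frac1{p-1}}\frac{ds}s . \tag{2.3}$$

**(F3) Truncation.** The measures $\mu[u_k]$ and $\mu[u]$ coincide on $\{u<k\}$. This follows from the main theorem and Lemma 2.9 of [KKT]. It is recorded in this form in the proof of the comparison principle in [PV, Section 3].

**(F4) Compactness** [KM1, Theorem 1.17], [TW]. Let a sequence of nonnegative $\mathcal A$-superharmonic functions be bounded in $L^q_{\rm loc}$. Then a subsequence converges a.e. to an $\mathcal A$-superharmonic function, and the Riesz measures converge to its Riesz measure in distributions.

If $p>N$, then $\mathcal A$-superharmonic functions are continuous and finite, and (F3) is immediate. In (F4) a subsequence then converges locally uniformly, and in $W^{1,p}_{\rm loc}$ by monotonicity.

## 3. Proof of Theorem D

The statement is local, so we may assume that the structural constants are uniform. Let $S=\{u=v=\infty\}$, a set of Lebesgue measure zero. Steps 1–5 prove
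$$\mu[\min(u,v)]\ge\omega|_S . \tag{3.1}$$
If $p>N$, then $S$ is empty, so in these steps we assume $p\le N$.

**Step 1: an integrable energy for the quotient.** Put
$$\ell=\log u-\log v,\qquad w=\min(\ell_+,1),\qquad E=\mathbf 1_{\{0<\ell<1\}}\,u^{p-1}D(\nabla\log u,\nabla\log v)\ge0 .$$
Let $H(s)=\int_0^se^{(p-1)\tau}d\tau$. Then $\nabla H(w)=(u/v)^{p-1}\nabla w$, and homogeneity gives
$$E=\mathcal A(\nabla u)\cdot\nabla w-\mathcal A(\nabla v)\cdot\nabla H(w).$$

Let $w^{(k)}$ and $E^{(k)}$ be the same quantities formed from $u_k,v_k$, and let $0\le\eta\in C_c^\infty(G)$. Test the supersolution $u_k$ with $\eta(1-w^{(k)})$ and the supersolution $v_k$ with $\eta H(w^{(k)})$. Adding the two inequalities gives
$$\int\eta E^{(k)}\le C\int(|\nabla u|+|\nabla v|)^{p-1}|\nabla\eta|<\infty .$$
We have $E^{(k)}\ge0$, and $E^{(k)}=E$ a.e. on $\{u<k,\ v<k\}$. Hence $E\in L^1_{\rm loc}(G)$.

**Step 2: averaging, and generic points.** Fix $0<\delta<1$ and consider the Radon measure
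$$\lambda=\frac1\delta\int_0^\delta\mu[\min(u,e^sv)]\,ds=-\operatorname{div}\big[\alpha(w)\mathcal A(\nabla u)+\beta(w)\mathcal A(\nabla v)\big], \tag{3.2}$$
where
$$\alpha(s)=(1-s/\delta)_+,\qquad\beta(s)=\delta^{-1}H(\min(s,\delta)).$$
On $[0,1]$ these functions are nonnegative and Lipschitz, and $\alpha+\beta\ge1$. As $\delta\to0$, the field in (3.2) tends to $\mathcal A(\nabla\min(u,v))$ in $L^1_{\rm loc}$. It therefore suffices to prove $\lambda\ge\omega|_S$.

By the Besicovitch differentiation theorem, $\omega$-a.e. $x\in S$ has the following properties, where $B_r=B(x,r)$ and $r\to0$:

* $\omega(B_r)>0$, and $\mu[u](B_r)+\mu[v](B_r)=O(\omega(B_r))$;
* $\int_{B_r}E=o(\omega(B_r))$, because $E\,dx$ gives no mass to $S$;
* $\lambda(B_r)/\omega(B_r)$ has a finite limit $\rho(x)$.

Moreover $\lambda\ge\rho\,\omega|_S$. Fix such a point $x$. We show that $\rho(x)\ge1$. Constants may now depend on $x$ and $\delta$.

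**Step 3: $w$ has vanishing mean oscillation at $x$.** By (A2),
$$|\nabla w|^p\le C_\varepsilon u^{1-p}E+\varepsilon\big(|\nabla\log u|^p+|\nabla\log v|^p\big).$$
Both parts of (2.2), together with $\omega\le\mu[u]$, give
$$r^{p-N}\int_{B_r}|\nabla w|^p\le CC_\varepsilon\frac{\int_{B_r}E}{\omega(B_r)}+C\varepsilon .$$
Let $r\to0$ and then $\varepsilon\to0$. The left side tends to zero. Let $\bar w_r$ be the mean of $w$ on $B_r$. Since $0\le w\le1$, the Poincaré inequality yields
$$r^{-N}\int_{B_r}|w-\bar w_r|^a\to0\qquad\text{for every }0<a<\infty . \tag{3.3}$$

**Step 4: radii at which the mass controls the gradients.** Put
$$m(r)=\big(r^{p-N}\omega(B_r)\big)^{1/(p-1)},\qquad I(r)=\inf_{B_r}u+\inf_{B_r}v .$$
The function $I$ is finite and nonincreasing. Since $x\in S$, lower semicontinuity gives $I(r)\to\infty$ as $r\to0$. By (2.3) and Step 2, for a small fixed $R$,
$$I(r)\le C+C\int_{r/2}^{2R}m(s)\frac{ds}s . \tag{3.4}$$

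We claim that, for some constant $C'$,
$$I(2r)-I(8r)\le C'm(r)\quad\text{along a sequence }r\to0 . \tag{3.5}$$
Otherwise, for every $\varepsilon>0$ there is $s_\varepsilon>0$ such that $m(s)\le\varepsilon(I(2s)-I(8s))$ for $s<s_\varepsilon$. For small $r$,
$$\int_{r/2}^{s_\varepsilon}\big(I(2s)-I(8s)\big)\frac{ds}s\le\int_r^{4r}I(s)\frac{ds}s\le I(r)\log4 .$$
Then (3.4) gives $I(r)\le C(\varepsilon)+C\varepsilon I(r)$. For small $\varepsilon$ this makes $I$ bounded, a contradiction. So (3.5) holds.

Apply (2.1) on $B_{2r}$ to $u-\inf_{B_{8r}}u$ and $v-\inf_{B_{8r}}v$. For the radii in (3.5) we obtain
$$\Big(r^{-N}\int_{B_{2r}}(|\nabla u|+|\nabla v|)^q\Big)^{\frac{p-1}q}\le C\Big(\frac{m(r)}r\Big)^{p-1}=Cr^{1-N}\omega(B_r). \tag{3.6}$$

**Step 5: freezing the quotient.** Let $r$ be one of these radii. Choose a radially nonincreasing cutoff $\eta_r\in C_c^\infty(B_{2r})$ with $\eta_r=1$ on $B_r$ and $|\nabla\eta_r|\le C/r$. By (3.2),
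$$\int\eta_r\,d\lambda=\alpha(\bar w_{2r})\int\eta_r\,d\mu[u]+\beta(\bar w_{2r})\int\eta_r\,d\mu[v]+\mathcal R_r,$$
where
$$|\mathcal R_r|\le\frac Cr\int_{B_{2r}}|w-\bar w_{2r}|\,(|\nabla u|+|\nabla v|)^{p-1}.$$
Since $q>p-1$, Hölder's inequality, (3.3) and (3.6) give $\mathcal R_r=o(\omega(B_r))$. We have $\alpha+\beta\ge1$ and $\int\eta_r\,d\omega\ge\omega(B_r)$. Therefore
$$\int\eta_r\,d\lambda\ge(1-o(1))\int\eta_r\,d\omega .$$
The superlevel sets of $\eta_r$ are balls centred at $x$ of radius at most $2r$. By the layer-cake formula, the quotient of the two integrals tends to $\rho(x)$. Thus $\rho(x)\ge1$, and (3.1) is proved.

**Step 6: conclusion.** By Fubini's theorem,
$$\Lambda_\theta=\int_0^\infty\theta'(c)\,\mu[\min(u,v+c)]\,dc . \tag{3.7}$$
Applying (3.1) to the pairs $(u,v+c)$ gives $\Lambda_\theta\ge\omega|_S$.

Next put $\vartheta=\theta(u_k-v_k)$ and $T_k=\{u<k,\ v<k\}$. For $0\le\eta\in C_c^\infty(G)$, (F1) and (F3) give
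$$\begin{aligned}
&\int\big[(1-\vartheta)\mathcal A(\nabla u_k)+\vartheta\mathcal A(\nabla v_k)\big]\cdot\nabla\eta\\
&\quad=\int\eta(1-\vartheta)\,d\mu[u_k]+\int\eta\vartheta\,d\mu[v_k]+\int\eta\,\theta'(u_k-v_k)D(\nabla u_k,\nabla v_k)\\
&\quad\ge\int_{T_k}\eta\,d\omega+\int_{T_k}\eta\,\theta'(u-v)D(\nabla u,\nabla v).
\end{aligned}$$
The set where exactly one of $u,v$ is infinite is $\omega$-null. Indeed,
$$\omega(\{u=\infty,\ v<k\})\le\mu[v_k](\{u=\infty\})=0,$$
and the same holds with $u,v$ exchanged. Letting $k\to\infty$, we obtain
$$\Lambda_\theta\ge\omega|_{G\setminus S}+\theta'(u-v)D(\nabla u,\nabla v)\,dx .$$
This lower bound is carried by $G\setminus S$, and the earlier one is carried by $S$. They therefore add, which proves (1.1). Letting $\theta\to\mathbf 1_{(0,\infty)}$ pointwise gives $\mu[\min(u,v)]\ge\omega$. ∎

## 4. Proof of Theorem C

We use only the following standard properties of a renormalized solution $u$ with datum $\mu\ge0$ [DMOP, KKT]. It has a nonnegative $\mathcal A$-superharmonic representative with Riesz measure $\mu$, and
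$$u_k\in W_0^{1,p}(\Omega),\qquad\int_\Omega F(\nabla u_k)\le k\,\mu(\Omega)\qquad(k>0). \tag{4.1}$$
The inequality comes from taking $u_k$ as the test function in the definition. If $\mu=0$, then $u=0$. So we may assume that $u,v>0$.

Fix $c>0$ and let $z=\min(u,v+c)$. Then $z_k\in W^{1,p}(\Omega)$, and $z_\delta=u_\delta$ for $0<\delta<c$. Approximate $u_\delta$ in $W^{1,p}_0(\Omega)$ and quasi-everywhere by nonnegative test functions. For $k>\delta$, Fatou's lemma gives
$$\int u_\delta\,d\mu[z_k]\le\int\mathcal A(\nabla z_k)\cdot\nabla z_\delta=\int F(\nabla u_\delta)\le\delta\,\mu(\Omega).$$
As $k\to\infty$, $\mu[z_k]\to\mu[z]$ vaguely. Since $u_\delta$ is nonnegative and lower semicontinuous, $\int u_\delta\,d\mu[z]\le\delta\mu(\Omega)$. Dividing by $\delta$ and letting $\delta\to0$ gives $\mu[z](\Omega)\le\mu(\Omega)$.

By (3.7), $\Lambda_\theta(\Omega)\le\mu(\Omega)$. Now (1.1) with $\omega=\mu$ forces $\theta'(u-v)D(\nabla u,\nabla v)=0$ a.e., for every admissible $\theta$. Hence $\nabla u=\nabla v$ a.e. on $\{u>v\}$.

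Let $\psi^{(k)}=\min((u_k-v_k)_+,1)\in W_0^{1,p}(\Omega)$. Its gradient vanishes a.e. on $\{u<k\}$, so
$$|\nabla\psi^{(k)}|\le|\nabla v|\,\mathbf 1_{\{k-1<v<k\}} .$$
By (4.1) for $v$, the integrals $\int_{\{k-1<v<k\}}|\nabla v|^p$ are bounded along a sequence of integers $k\to\infty$. Also $|\{v>k-1\}|\to0$. By Hölder's inequality, $\|\nabla\psi^{(k)}\|_{L^1}\to0$ along that sequence. The Poincaré inequality and Fatou's lemma give $\min((u-v)_+,1)=0$ a.e. ∎

## 5. Testing across singularities

### 5.1. The case $V=0$

**Proposition 5.1.** *Let $u,v$ be positive and $\mathcal A$-superharmonic in $G\subset\mathbb R^N$, with $\mu[u]\le\mu[v]$. Let $t>1$ and $g=u+|\nabla u|+|\nabla v|$.*

1. *For every $\gamma\in\mathbb R$, we have $u^\gamma g^p\,\mathbf 1_{\{u>tv\}}\in L^1_{\rm loc}(G)$.*
2. *Let $\psi_1,\psi_2\in W^{1,p}(G)$ have compact support, vanish a.e. on $\{u\le tv\}$, and satisfy $0\le\psi_1\le\psi_2$. Then*
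$$\int\mathcal A(\nabla u)\cdot\nabla\psi_1\le\int\mathcal A(\nabla v)\cdot\nabla\psi_2 .$$

*Proof.* (1) Call a function $f\ge0$ *good* if $f\,\mathbf 1_{\{u>tv\}}\in L^1_{\rm loc}$ for every $t>1$. By (2.1), $u^\gamma g^{p-1}$ is good for $\gamma=q-p+1>0$. Suppose that it is good for some $\gamma>0$.

Apply (1.1) to the pair $(u,tv)$ with $\omega=\mu[u]$. For $0\le\eta\in C_c^\infty(G)$ this gives
$$\int\eta\,\theta'(u-tv)D(\nabla u,t\nabla v)\le\int\theta(u-tv)\big(\mathcal A(t\nabla v)-\mathcal A(\nabla u)\big)\cdot\nabla\eta .$$
The inequality is linear in $\theta$, so the normalization of $\theta$ can be dropped. Letting $\theta'(s)\uparrow\gamma s^{\gamma-1}$ on $(0,\infty)$, we find
$$(u-tv)^{\gamma-1}D(\nabla u,t\nabla v)\,\mathbf 1_{\{u>tv\}}\in L^1_{\rm loc}\qquad(t>1).$$

Given $t>1$, choose $1<t_1<t_2<t$. On $\{u>tv\}$, both $u-t_1v$ and $u-t_2v$ are comparable to $u$. We have $|\xi|^p+|\zeta|^p\le C\sum_i|\xi-t_i\zeta|^p$. So (A2), with $\varepsilon$ small, gives
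$$|\xi|^p+|\zeta|^p\le C\big(D(\xi,t_1\zeta)+D(\xi,t_2\zeta)\big).$$
Together with $u^{\gamma-1+p}\le u^\gamma g^{p-1}$, this shows that $u^{\gamma-1}g^p$ is good.

Put $\kappa=(\gamma+p-1)/p$ and $z=u^\kappa(1-tv/u)_+$. This is a locally Lipschitz function of $(\log u,\log v)$, so it is absolutely continuous on almost all coordinate lines. Moreover,
$$|z|+|\nabla z|\le Cu^{\kappa-1}g\,\mathbf 1_{\{u>tv\}}\in L^p_{\rm loc}.$$
Thus $z\in W^{1,p}_{\rm loc}\subset L^{pN'}_{\rm loc}$, where $N'=N/(N-1)$. Since $t>1$ is arbitrary, $u^{pN'\kappa}$ is good.

By Young's inequality,
$$u^{\gamma+(N'-1)\kappa}g^{p-1}\le u^{\gamma-1}g^p+u^{pN'\kappa}.$$
So $\gamma$ may be increased by $(N'-1)\kappa\ge(N'-1)(p-1)/p$. Iterating, $u^{\gamma-1}g^p$ is good for arbitrarily large $\gamma$. Since $u$ is locally bounded away from zero, (1) follows.

(2) By (1), $\nabla u$ and $\nabla v$ are locally $p$-integrable on $\{u>tv\}$. By truncation we may therefore assume that the $\psi_i$ are bounded. We take quasicontinuous representatives.

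Let $\tau_k=\min(1,(k-\max(u,v))_+)$. By (F3), $\mu[u_k]\le\mu[v_k]$ on $\{\tau_k>0\}$. Hence
$$\int\mathcal A(\nabla u)\cdot\nabla(\tau_k\psi_1)=\int\tau_k\psi_1\,d\mu[u_k]\le\int\tau_k\psi_2\,d\mu[v_k]=\int\mathcal A(\nabla v)\cdot\nabla(\tau_k\psi_2).$$
The terms containing $\nabla\tau_k$ are bounded by a constant times the integral of $g^p$ over $\operatorname{supp}\psi_2\cap\{u>tv,\ u>k-1\}$. This tends to zero by (1). Let $k\to\infty$. ∎

### 5.2. Removing the potential

Let $G\Subset\Omega$ be a domain. Choose $M$ so large that
$$b(x,y):=M-V(x)y^p/p\ge1\quad\text{on }G\times(1,2).$$
On $G\times(1,2)\subset\mathbb R^{n+1}$ define
$$\widehat{\mathcal A}\big((x,y),(\xi,\tau)\big)=\big(\mathcal A(x,\xi),\ b(x,y)|\tau|^{p-2}\tau\big),\qquad\hat u(x,y)=y\,u(x).$$
The field $\widehat{\mathcal A}$ satisfies (A1) and (A2). We have $\nabla\hat u=(y\nabla u,u)$ and $-\partial_yb=Vy^{p-1}$. For $u\ge0$ and compactly supported test functions $\psi$, an integration by parts in $y$ gives
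$$\iint\widehat{\mathcal A}(\nabla\hat u)\cdot\nabla\psi\,dx\,dy=\int_1^2y^{p-1}\int_G\big(\mathcal A(\nabla u)\cdot\nabla_x\psi+Vu^{p-1}\psi\big)\,dx\,dy . \tag{5.1}$$

Thus $u$ is a supersolution of $Q'u=0$ exactly when $\hat u$ is an $\widehat{\mathcal A}$-supersolution. The lift of $\min(u,kh)$ is $\min(\hat u,k\hat h)$. By (F1), a positive function $u$ is therefore $Q$-superharmonic if and only if $\hat u$ is $\widehat{\mathcal A}$-superharmonic for every $G$. This has the following consequences for $Q$-superharmonic functions.

* $Q'u$ is a Radon measure, $\mu[\hat u]=Q'u\otimes y^{p-1}dy$, and $\log u\in W^{1,p}_{\rm loc}(\Omega)$.
* Outside $\operatorname{supp}Q'u$, the function $u$ is locally bounded by (F2). Hence it is a solution there.
* Removability of sets of zero capacity and the compactness property (F4) carry over. In (F4), the limit is either $Q$-superharmonic or identically zero.
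* By (2.1) and a chain of balls, for compact $K\subset G$ and $x_1\in G$,
$$\int_K\big(u^q+|\nabla u|^q\big)\le C\,u(x_1)^q . \tag{5.2}$$
This needs $u$ to be $Q$-superharmonic only in $G$.

Finally, apply Proposition 5.1 to $\hat u,\hat v$, using the test functions $\psi_i(x)\eta(y)$ with $0\le\eta\in C_c^\infty(1,2)$. By (5.1) we obtain the following.

**Corollary 5.2.** *Let $u,v$ be $Q$-superharmonic with $Q'u\le Q'v$. Then Proposition 5.1(1) holds in $\Omega$. For $\psi_1,\psi_2$ as in Proposition 5.1(2),*
$$\int\big(\mathcal A(\nabla u)\cdot\nabla\psi_1+Vu^{p-1}\psi_1\big)\le\int\big(\mathcal A(\nabla v)\cdot\nabla\psi_2+Vv^{p-1}\psi_2\big).$$

## 6. Proof of Theorem A

With $\xi=\nabla\varphi$ and $\zeta=\varphi\nabla u/u$, condition (A3) gives
$$\begin{aligned}L(\varphi,u)&=F(\xi)-F(\zeta)-p\mathcal A(\zeta)\cdot(\xi-\zeta)\\&=p\int_0^1\big(\mathcal A(\zeta+s(\xi-\zeta))-\mathcal A(\zeta)\big)\cdot(\xi-\zeta)\,ds .\end{aligned}$$
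The integrand is nonnegative and nondecreasing in $s$. Hence $L(\varphi,u)\ge pD(\frac{\xi+\zeta}2,\zeta)$. In particular, $L(\varphi,u)$ vanishes exactly where $\nabla(\varphi/u)=0$. By (A2), locally,
$$|\nabla(\varphi/u)|^p\le C_\varepsilon u^{-p}L(\varphi,u)+\varepsilon(\varphi/u)^p|\nabla\log u|^p . \tag{6.1}$$

We also have $L(\varphi,u)\le C(|\nabla\varphi|^p+\varphi^p|\nabla\log u|^p)$. So, on compact sets where $u$ is positive and continuous, $\int L(\varphi,u)$ is continuous under uniformly bounded $W^{1,p}$ convergence of $\varphi$. Finally,
$$L(\min(\varphi,u),u)=L(\varphi,u)\mathbf 1_{\{\varphi<u\}}\quad\text{a.e.} \tag{6.2}$$

**Lemma 6.1.** *Let $u$, defined in $\Omega\setminus K_0$, satisfy* (N), *and let $K'\subset\Omega$ be compact. Then the $\varphi_j$ can be chosen on all of $\Omega\setminus K_0$ so that*
$$0\le\varphi_j\le u,\qquad\varphi_j\to u\ \text{ a.e.},\qquad\int_{\Omega\setminus K_0}L(\varphi_j,u)\to0,$$
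*and $\varphi_j=u$ on $O\setminus K_0$ for a fixed neighbourhood $O$ of $K_0\cup K'$.*

*Proof.* By (6.2) we may assume $\varphi_j\le u$. Then (6.1) gives $\nabla(\varphi_j/u)\to0$ in $L^p_{\rm loc}(\Omega\setminus K)$. Hence $\varphi_j\to u$ in $W^{1,p}_{\rm loc}(\Omega\setminus K)$.

Choose $\chi\in C_c^\infty(\Omega)$ with $0\le\chi\le1$ and $\chi=1$ on an open set $O\supset K\cup K'$. Replace $\varphi_j$ by $\chi u+(1-\chi)\varphi_j$. The Lagrangian is then zero on $O$ and unchanged outside $\operatorname{supp}\chi$. On the compact set $\operatorname{supp}\chi\setminus O$, its integral tends to zero by continuity. ∎

**Lemma 6.2.** *Let $u$ be a positive solution in a domain $G\subset\Omega$, and let $B\Subset G$ be a ball. Suppose that $0\le\varphi_j\in C_c^\infty(\Omega)$, $\int_B\varphi_j^p=1$ and $\int_GL(\varphi_j,u)\to0$. Then a subsequence converges a.e. in $G$ to $cu$, for some $c>0$.*

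*Proof.* Choose a ball $B'$ with $B\Subset B'\Subset G$. Testing the equation with $|\psi|^pu^{1-p}$ and using Young's inequality gives
$$\int|\psi|^p|\nabla\log u|^p\le C\|\psi\|_{W^{1,p}}^p$$
for $\psi\in C_c^\infty(B')$, and hence for $\psi\in W_0^{1,p}(B')$.

Apply this to a Sobolev extension of $w_j=\varphi_j/u$ from $B$. Then (6.1) gives
$$\int_B|\nabla w_j|^p\le C_\varepsilon\int_BL(\varphi_j,u)+C\varepsilon\Big(1+\int_B|\nabla w_j|^p\Big).$$
So $\nabla w_j\to0$ in $L^p(B)$, and a subsequence of $w_j$ converges in $L^p(B)$ to a constant $c>0$.

By (6.1) again, $\nabla\log(1+w_j)\to0$ in $L^p_{\rm loc}(G)$. The Poincaré inequality along chains of balls gives $\log(1+w_j)\to\log(1+c)$ in $L^p_{\rm loc}(G)$. Pass to an a.e. convergent subsequence. ∎

**Proposition 6.3.** *Let $K\subset\Omega$ be compact and nonempty. In $\Omega\setminus K$, let $u$ be a positive continuous subsolution satisfying* (N), *and let $v$ be a positive continuous supersolution. If $\limsup u/v\le1$ at every point of $\partial K$, then $u\le v$.*

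*Proof.* Fix $t>1$ and put $\tilde v=tv$. Take $\varphi_j$ from Lemma 6.1 and set $\Phi=(\varphi_j^p-\tilde v^p)_+$. Since $u<\tilde v$ near $K$, the function $\Phi$ has compact support in $\Omega\setminus K$.

Test $u$ with $\Phi u^{1-p}$ and $\tilde v$ with $\Phi\tilde v^{1-p}$. Both potential terms equal $\int V\Phi$, so
$$\int\mathcal A(\nabla u)\cdot\nabla(\Phi u^{1-p})\le\int\mathcal A(\nabla\tilde v)\cdot\nabla(\Phi\tilde v^{1-p}). \tag{6.3}$$
On $\{\varphi_j>\tilde v\}$, the left integrand is
$$F(\nabla\varphi_j)-L(\varphi_j,u)-F(\nabla\tilde v)+L(\tilde v,u),$$
and the right integrand is
$$F(\nabla\varphi_j)-L(\varphi_j,\tilde v)-F(\nabla\tilde v).$$
Elsewhere both vanish a.e. Therefore
$$\int_{\{\varphi_j>\tilde v\}}\big(L(\tilde v,u)+L(\varphi_j,\tilde v)\big)\le\int L(\varphi_j,u)\to0 . \tag{6.4}$$

By Fatou's lemma, $L(\tilde v,u)=0$ a.e. on $\{u>\tilde v\}$. Thus $(\log(u/\tilde v))_+$ is locally constant. It vanishes near $K$, and every component of $\Omega\setminus K$ has a boundary point in $K$. Hence $u\le tv$. Let $t\downarrow1$. ∎

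**Proof of Theorem A.** The implication (a)$\Rightarrow$(b) is trivial, and (d)$\Rightarrow$(a) follows from Proposition 6.3.

(c)$\Rightarrow$(d). Fix one smooth set $U$. The set $\Omega\setminus\overline U$ has finitely many components. In each of them choose a ball $B$, apply Lemma 6.2 to the sequence given by (c), and divide by the resulting constant $c$. Using these sequences on their respective components gives (N) with $K=\overline U$.

(d)$\Rightarrow$(c). Apply Lemma 6.1 with $K'=\overline U\cup\overline B$. Multiply $\varphi_j$ by a fixed nonnegative smooth function that vanishes near $K_0$ and equals $1$ near $\Omega\setminus U$. Then mollify at a sufficiently small scale and normalize in $L^p(B)$. The normalizing factors converge to $\|u\|_{L^p(B)}^{-1}$.

(b)$\Rightarrow$(d). Choose a nonempty smooth compact $K$ with $K_1\subset\operatorname{int}K$. Choose $\chi\in C_c^\infty(\Omega)$ with $0\le\chi\le1$ and $\chi=1$ near $K$. Let $\Omega_j\supset\operatorname{supp}\chi$ be a smooth exhaustion of $\Omega$. Put
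$$G_j=\Omega_j\setminus K,\qquad X_j=\{\varphi\in L^\infty(G_j):\varphi-\chi u\in W_0^{1,p}(G_j)\}.$$
Extend the elements of $X_j$ by zero outside $\Omega_j$.

For $\varphi\in X_j$, the function $|\varphi|^pu^{1-p}-\chi u$ lies in $W_0^{1,p}(G_j)$. Testing the equation for $u$ with it gives
$$J(\varphi):=\int_{\Omega\setminus K}\big(F(\nabla\varphi)+V|\varphi|^p\big)=\int_{\Omega\setminus K}L(|\varphi|,u)+c_0, \tag{6.5}$$
where $c_0=\int_{\Omega\setminus K}(\mathcal A(\nabla u)\cdot\nabla(\chi u)+V\chi u^p)$ is independent of $\varphi$ and $j$.

By the direct method, $J$ has a minimizer $\varphi_j$ on $\{\varphi\in X_j:0\le\varphi\le u\}$. By (6.2) and (6.5), replacing $\varphi$ by $\min(|\varphi|,u)$ does not increase $J$. So $\varphi_j$ minimizes $J$ on all of $X_j$, and it is a solution in $G_j$.

Since $J(\varphi_j)\le J(\chi u)$, (6.5) and (6.1) show that $(\varphi_j)$ is bounded in each $W^{1,p}(G_i)$. A subsequence converges to a function $v$, weakly in these spaces and locally uniformly in $\Omega\setminus K$. For $0\le\eta\in C_c^\infty(\Omega\setminus K)$, testing the equation for $\varphi_j$ with $\eta(\varphi_j-v)$ gives $\int\eta D(\nabla\varphi_j,\nabla v)\to0$. By (A2), the convergence is strong in $W^{1,p}_{\rm loc}(\Omega\setminus K)$.

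Thus $v$ is a solution with $0\le v\le u$, and its trace on $\partial K$ is $u$. It is continuous up to $\partial K$. It is positive in each component of $\Omega\setminus K$ by the Harnack inequality. Now (b) gives $u\le v$, so $v=u$.

Test the equation for $\varphi_j$ with $(1-\chi)\varphi_j$, and the equation for $u$ with $(1-\chi)\varphi_j^pu^{1-p}$. Subtracting gives
$$\int(1-\chi)L(\varphi_j,u)=\int\big(\varphi_j\mathcal A(\nabla\varphi_j)-\varphi_j^pu^{1-p}\mathcal A(\nabla u)\big)\cdot\nabla\chi .$$
The right side tends to zero, because $\varphi_j\to u$ uniformly and in $W^{1,p}$ near $\operatorname{supp}\nabla\chi$. This proves (N), with the compact set $\operatorname{supp}\chi$. ∎

*Remark.* In [PT2], supersolutions are required to be $C^1$. This gives the same class $\mathcal M_{\Omega,K_0}$. Indeed, the only competitor used in (b)$\Rightarrow$(d) is a solution, and for the $p$-Laplacian solutions are $C^1$.

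## 7. Proof of Theorem B

### Part 1

We prove a slightly more general statement.

> $(\ast)$ If $u,v$ are $Q$-superharmonic, $u$ has minimal growth and $Q'u\le Q'v$, then either $u\le v$, or $u/v$ is constant and $Q'u=0$.

Let $K_0=\operatorname{supp}Q'u$. By Theorem A, $u$ satisfies (N). Take $\varphi_j$ from Lemma 6.1 and extend it by $u$ on $K_0$. Fix $t>1$, and put
$$\tilde v=tv,\qquad\Phi=(\varphi_j^p-\tilde v^p)_+,\qquad\psi_1=\Phi u^{1-p},\qquad\psi_2=\Phi v^{1-p}.$$
The functions $\psi_i$ have compact support, vanish a.e. on $\{u\le tv\}$, and satisfy $0\le\psi_1\le\psi_2$.

They also belong to $W^{1,p}$. Away from $K_0$ this is clear, because $u$ is locally bounded and $v$ can be replaced by a truncation. Near $K_0$ we have $\varphi_j=u$. There the $\psi_i$ are locally Lipschitz functions of $(\log u,\log v)$, so they are absolutely continuous on almost all coordinate lines. They satisfy
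$$|\psi_i|+|\nabla\psi_i|\le Cu^p\,(u+|\nabla u|+|\nabla v|)\,\mathbf 1_{\{u>tv\}},$$
and the right side is in $L^p_{\rm loc}$ by Corollary 5.2.

In the inequality of Corollary 5.2, both potential terms equal $\int V\Phi$. By homogeneity, what remains is exactly (6.3). Hence (6.4) holds, and $(\log(u/tv))_+\in W^{1,p}_{\rm loc}(\Omega)$ is constant.

If this constant is zero for every $t>1$, then $u\le v$. Otherwise $u=cv$ with $c>1$. In that case
$$Q'u=c^{p-1}Q'v\ge c^{p-1}Q'u,$$
so $Q'u=0$. This proves $(\ast)$ and part 1.

### Criticality

If $u$ is a positive solution in $\Omega$, testing with $\varphi^pu^{1-p}$ gives $Q(\varphi)=\int L(\varphi,u)$ for bounded, compactly supported $0\le\varphi\in W^{1,p}$. We draw two conclusions.

* If some positive solution in $\Omega$ has minimal growth, then $Q$ is critical. This follows from Theorem A, Lemma 6.1 with $K_0=\emptyset$ and $K'$ a closed ball, and mollification.
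* If $Q$ is critical, then $h$ satisfies (N) by Lemma 6.2, so $h$ has minimal growth. Applying $(\ast)$ to $u=ch$ with $c$ large shows that every $Q$-superharmonic function is a multiple of $h$.

### Part 2

Let $Q$ be subcritical. By the first conclusion, $Q'u\ne0$ for every $Q$-superharmonic $u$ of minimal growth. Injectivity then follows from part 1.

Now let $\mu\ne0$ have compact support. Let $f_j\ge0$ be mollifications of $\mu$ converging to $\mu$, all supported in a compact set $K\subset\Omega$. Let $\Omega_j\supset K$ be an exhaustion by smooth domains.

Cover $\overline{\Omega_j}$ by finitely many balls. Subcriticality then gives $Q(\varphi)\ge c(j)\|\varphi\|_p^p$ on $W_0^{1,p}(\Omega_j)$, with $c(j)>0$. Since $V$ is bounded on $\Omega_j$, the functional $Q$ is coercive there. Minimizing $Q(\varphi)/p-\int f_j\varphi$ produces a positive solution $z_j\in C(\overline{\Omega_j})$ of
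$$Q'z_j=f_j\ \text{ in }\Omega_j,\qquad z_j=0\ \text{ on }\partial\Omega_j .$$

Fix $x_1\in\Omega_1\setminus K$ and put $c_j=z_j(x_1)$. Testing with a cutoff equal to $1$ on $K$ and using (5.2), we get $\mu(\Omega)\le Cc_j^{p-1}$. By (5.2) and (F4), along a subsequence,
$$c_j^{1-p}\to a\in[0,\infty),\qquad z_j/c_j\to u\ \text{ a.e.},\qquad Q'u=a\mu .$$
The convergence is locally uniform in $\Omega\setminus K$. So $u(x_1)=1$, and $u$ is $Q$-superharmonic.

We check that $u\in\mathcal M_{\Omega,K}$. Let $K'$ be a smooth compact set with $K\subset\operatorname{int}K'$, and let $v$ be a competitor with $u\le v$ on $\partial K'$. For $t>1$ and large $j$, the function $((z_j/c_j)^p-(tv)^p)_+$ has compact support in $\Omega_j\setminus K'$. Repeat the computation (6.3)–(6.4) with $z_j/c_j$ in the roles of both $u$ and $\varphi_j$. The right side of (6.4) is then zero, and we get $z_j/c_j\le tv$ in $\Omega_j\setminus K'$. Letting $j\to\infty$ and $t\downarrow1$ gives $u\le v$.

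So $u$ has minimal growth. Hence $a\ne0$, and $\mathcal G\mu=a^{-1/(p-1)}u$ is the required function.

### Part 3

By Theorem A, all the listed functions belong to $\mathcal M_{\Omega,K}$. Conversely, let $u\in\mathcal M_{\Omega,K}$.

If $K$ has zero capacity, then $u$ extends to a $Q$-superharmonic function with $\operatorname{supp}Q'u\subset K$. The claim follows from part 2, or from the description of the critical case above.

It remains to treat $K=\{x_0\}$ with $p>n$. Let $z=\mathcal G\delta_{x_0}$ in the subcritical case and $z=h$ in the critical case. Since $\log z\in W^{1,p}_{\rm loc}$, the function $z$ is continuous, finite and positive at $x_0$. Write $S_r=\partial B(x_0,r)$. Both $u$ and $z$ belong to $\mathcal M_{\Omega,\{x_0\}}$, so
$$\min_{S_r}\frac uz\le\frac uz\le\max_{S_r}\frac uz\qquad\text{in }\Omega\setminus B(x_0,r). \tag{7.1}$$
In particular, $l=\liminf_{x\to x_0}u(x)$ is finite.

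For $\varepsilon>0$, the function $\tilde u=u-l+\varepsilon$ is at least $\varepsilon/2$ in a punctured neighbourhood of $x_0$. There it solves the equation with the bounded potential $V(u/\tilde u)^{p-1}$. Rescaling $S_r$ to the unit sphere multiplies this potential by $r^p$. So for $r<r(\varepsilon)$, the Harnack inequality holds for $\tilde u$ on $S_r$ with a constant independent of $\varepsilon$.

There are arbitrarily small $r$ with $\min_{S_r}\tilde u\le2\varepsilon$. For these, $|u-l|\le C\varepsilon$ on $S_r$. Letting $r\to0$ and $\varepsilon\to0$ in (7.1) shows that $u/z$ is constant.

### Part 4

Since $Q'v\ne0$, the functional $Q$ is subcritical. Let $\Omega_j$ be an exhaustion with $\sigma(\Omega_1)>0$. By part 1, the functions $\mathcal G(\sigma|_{\Omega_j})$ increase with $j$. They lie below every $Q$-superharmonic $v$ with $Q'v\ge\sigma$. Their limit is therefore $Q$-superharmonic and lies below every such $v$. By (F4), its measure is $\sigma$. ∎
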